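\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}

\title{Some spherical space forms are not even\\ stably non-negatively curved}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth free actions of finite groups on $S^5$, and on homotopy spheres of higher dimensions, whose quotients are not homotopy equivalent to any complete manifold of non-negative sectional curvature. The stable converse soul question therefore has a negative answer for every vector bundle over these quotients. The groups themselves are fundamental groups of round space forms. The examples rest on a general restriction: at all large primes, an almost non-negatively curved space form is linear up to homotopy. No lower volume bound, upper curvature bound or continuous symmetry is assumed.
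\end{abstract}

The term \emph{spherical space form} has a geometric and a topological meaning. In geometry, it refers to a quotient of the unit sphere by a free orthogonal action of a finite group. We call these space forms \emph{round}; they are classified in \cite{Wolf}. In topology, and in this paper, it refers to any closed smooth manifold whose universal cover is a homotopy sphere. By work of Petrie \cite{Petrie} and of Madsen, Thomas and Wall \cite{MTW}, the second class is much larger than the first, even up to homotopy equivalence. See \cite{Ham} for a survey.

We are interested in how much of the curvature of the sphere survives in this larger class. The background is the following result of Rigas \cite{Rigas}. Throughout, curvature means sectional curvature and all metrics are complete.

\begin{maintheorem}[Rigas]\label{thm:old}
For every real vector bundle $E$ over a sphere, there is a $k$ such that $E\times\RR^k$ admits non-negative curvature.
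\end{maintheorem}

In the terminology of Hemmert and Zibrowius \cite{HZ}, spheres have the \emph{stable converse soul property}. The same is known for many homogeneous spaces \cite{GZ}, and the Witt ring computations of \cite{HZ} supply further flag varieties with this property. Stabilization removes a good deal of information. For instance, all exotic spheres have the property, including those without positive scalar curvature \cite{GZ}.

Does the property pass to finite quotients of spheres? It does not, and it can fail for all bundles at once. Recall that a closed manifold is \emph{almost non-negatively curved} if, for every $\varepsilon>0$, it has a metric with $\sec\cdot\diam^2\geq-\varepsilon$. This condition passes to finite covers.

\begin{maintheorem}\label{thm:main}
Let $n$ be odd, with $n+1$ not a power of two; for example, $n=5$. For infinitely many groups $\Gamma$ of odd order, there is an $n$-dimensional spherical space form $M$ with fundamental group $\Gamma$ such that:
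\begin{enumerate}
\item[(a)] $\Gamma$ is also the fundamental group of a round space form of dimension $n$.
\item[(b)] $M$ is not homotopy equivalent to an almost non-negatively curved manifold, nor to a complete non-negatively curved manifold of any dimension.
\end{enumerate}
\end{maintheorem}

For $n=5$, the universal cover is the standard sphere. The classical obstructions do not detect these manifolds. They have the homotopy and homology groups of round space forms, and for $n=5$ they admit positive scalar curvature \cite{KS}. We know of no earlier example of a space form with property (b).

The obstruction we use applies to all space forms.

\begin{maintheorem}\label{thm:linear}
For each odd $n\geq3$ there is a constant $C(n)$ with the following property. Let $\Sigma/\Gamma$ be an almost non-negatively curved spherical space form of dimension $n$. Let $A\subset\Gamma$ be a normal cyclic subgroup whose order has no prime factor $\leq C(n)$. Then $\Sigma$ is $A$-equivariantly homotopy equivalent to the unit sphere of an orthogonal representation of $A$ whose isomorphism class is invariant under conjugation by $\Gamma$.
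\end{maintheorem}

The content lies in the invariance, since every free action of a cyclic group on a sphere is linear up to homotopy.

\begin{example}[dimension five]
Write $C_m$ for the cyclic group of order $m$. Take $\Gamma=C_p\times(C_\ell\rtimes C_9)$, where $p$ and $\ell$ are distinct large primes and $C_9$ acts through $C_3$. Take $A=C_p\times C_\ell$. An invariant representation that is free on $S^5$ consists of three planes, which are permuted by $C_9$. The central subgroup $C_p$ must rotate all three at the same speed. So the product of the rotation numbers is a cube modulo $p$. We will see that, for suitable $p$ and $\ell$, smooth actions need not obey this rule.
\end{example}

Theorem~\ref{thm:linear} in turn follows from a statement about arbitrary manifolds. For a character $\chi$ of finite order, we write $\tau(M,\chi)$ for the absolute value of the Reidemeister torsion (see \S\,\ref{sec:torsion}).

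\begin{maintheorem}\label{thm:torsion}
For each $n$ there is a constant $C(n)$ with the following property. Let $M$ be a closed connected Riemannian $n$-manifold with $\sec\cdot\diam^2\geq-1/C(n)$. Let $A$ be a finite abelian quotient of $\pi_1M$ whose order has no prime factor $\leq C(n)$. Then there are elements $g_1,\dots,g_s$ $(s\geq0)$, each of which generates $A$, and signs $e_j=\pm1$, such that for every non-trivial character $\chi$ of $A$
\[
H_*(M;\chi)=0\qquad\text{and}\qquad \tau(M,\chi)=\prod_{j=1}^s|1-\chi(g_j)|^{e_j}.
\]
\end{maintheorem}

For our application it is essential that each $g_j$ is a generator, and that one formula serves all characters.

\begin{remark}[earlier work]
The proof uses several known ideas. The induction on scales goes back to Gromov's Betti number theorem \cite{Gromov}, and in the form of iterated rescaling to Yamaguchi \cite{Yam}. The covers we use are the good coverings of Mitsuishi and Yamaguchi \cite{MY}, built from Perelman's concave functions \cite{Per,Kap} and lifted to collapsing sequences as in Fujioka's work \cite{Fuj}. Controlling monodromy by gradient flows is an idea of Kapovitch, Petrunin and Tuschmann \cite{KPT}. The examples are built with the methods of Swan \cite{Swan} and of \cite{MTW}. Reidemeister torsion also appears in the recent preprint \cite{Pinch} on the pinching problem.
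\end{remark}

\subsection*{Applications to the Stable Converse Soul Question}
In \cite{GZ}, this question is posed for vector bundles over any compact manifold. It is noted there that the answer is negative for all bundles when the base violates Gromov's Betti number bound. As a vector bundle is homotopy equivalent to its base, Theorem~\ref{thm:main} gives:

\begin{cor*}
There is a smooth finite quotient of $S^5$ over which no vector bundle, of any rank, admits non-negative curvature.
\end{cor*}

This does not settle the question for bases that are themselves non-negatively curved, such as flag varieties. Our constants $C(n)$ come from a compactness argument and are not effective. We also do not decide whether Petrie's non-linear groups occur for non-negatively curved space forms.

\section{Overview}
Consider a space form $\Sigma/\Gamma$ and a subgroup $A$ as in Theorem~\ref{thm:linear}. Each of the following conditions implies the next.
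\begin{description}
\item[(curv)] $\Sigma/\Gamma$ is almost non-negatively curved.
\item[(cyc)] The torsion of $\Sigma/A$ has the form given in Theorem~\ref{thm:torsion}.
\item[(lin)] $\Sigma$ is $A$-homotopy equivalent to the sphere of a $\Gamma$-invariant representation of $A$.
\end{description}

The first implication is proved in \S\,\ref{sec:geometry}. We cover the manifold by sets whose intersections are homeomorphic to much smaller balls, cover those balls in the same way, and so on. This ends after boundedly many steps. Each ball sees a subgroup of $A$. As long as this subgroup does not change, the torsion is computed by inclusion and exclusion. When it does change, the larger ball fibres over a torus, and we compute its torsion from the monodromy.

The second implication, in \S\,\ref{sec:linear}, is an application of Franz's independence lemma. Unlike (cyc), condition (lin) depends only on the homotopy type. In \S\,\ref{sec:examples} we violate it by reattaching the top cell of a round space form along a suitable unit, and then applying surgery.

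\section{The setup}

\subsection{Torsion}\label{sec:torsion}
Let $P$ be a compact connected polyhedron with a homomorphism from $\pi_1P$ to a finite abelian group $A$. We call the image of a loop its \emph{holonomy}. Every connected subspace $Q$ then has a \emph{holonomy group} $H\subset A$. A character $\chi$ of $A$ defines a local system of complex lines. We call $Q$ \emph{$\chi$-acyclic} if $H_*(Q;\chi)=0$. For a $\chi$-acyclic polyhedron, the number $\tau(Q,\chi)>0$ is defined. It has the following standard properties \cite{Milnor,Milnor2,Cohen}.
\begin{enumerate}
\item[(T1)] It is invariant under homeomorphisms that respect holonomy \cite{Chapman}.
\item[(T2)] Suppose $Q$ is a finite union of subpolyhedra $U_\alpha$, all of whose intersections $U_I=\bigcap_{\alpha\in I}U_\alpha$ ($I\neq\emptyset$) are $\chi$-acyclic. Then so is $Q$, and $\tau(Q,\chi)=\prod_I\tau(U_I,\chi)^{(-1)^{|I|-1}}$.
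\item[(T3)] Let $Q\to S^1$ be a smooth bundle with compact fibre $F$, and let $\phi_j$ be the monodromy on $H_j(F;\chi)$. If no $\phi_j$ has the eigenvalue $1$, then $Q$ is $\chi$-acyclic and $\tau(Q,\chi)=\prod_j|\det(1-\phi_j)|^{(-1)^j}$. In particular, $\tau(Q,\chi)=1$ if $F$ is $\chi$-acyclic.
\item[(T4)] A homotopy equivalence that respects holonomy multiplies $\tau(Q,\chi)$ by $|\chi(u)|$, for a unit $u\in\ZZ[A]$ independent of $\chi$.
\end{enumerate}
We call an inclusion \emph{trivial} if it is homotopic to a homeomorphism. A trivial inclusion preserves holonomy groups, homology and torsion.

\begin{defn}
A connected $Q$ with holonomy group $H$ is \textbf{cyclotomic} if there are finitely many generators $g_j$ of $H$ and signs $e_j$ such that, for every character $\chi$ that is non-trivial on $H$, the space $Q$ is $\chi$-acyclic with $\tau(Q,\chi)=\prod_j|1-\chi(g_j)|^{e_j}$. Here each $g_j$ generates $H$ on its own, and the empty product is allowed.
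\end{defn}

\subsection{Limits and lifts}
We fix a non-principal ultrafilter on the indices $i$. Limits are taken along it, and assertions about the $i$-th term of a sequence are meant for all $i$ in some member of the ultrafilter. Constants do not depend on $i$. An estimate that holds for every sequence of points in a region holds uniformly there, as one sees by choosing a worst point for each $i$.

Let $(M_i,x_i)$ be closed Riemannian $n$-manifolds with $\sec\geq-o(1)$. Their pointed limit $(Y,y)$ is a proper Alexandrov space of non-negative curvature \cite{BBI}. We write $|zz'|$ for distances and $d_z$ for the distance function from $z$.

A \emph{lift} of a function $f$ on an open subset of $Y$ is a sequence of smooth functions $f_i$ on the corresponding regions of $M_i$ such that, over each compact subset, $f_i\to f$ uniformly and $\Hess f_i\leq\lambda$ for some constant $\lambda$. The lift is \emph{sharp} if $\Hess f_i\leq o(1)$. By Greene--Wu smoothing \cite{GW}, it suffices to find continuous functions that satisfy these bounds in the barrier sense. Hence finite sums and minima of liftable functions are liftable.

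\begin{lem}\label{lem:lift}
Let $f_i$ be a lift of $f$.
\begin{enumerate}
\item[(a)] If $f$ is $L$-Lipschitz, then $|\nabla f_i|\leq L+o(1)$.
\item[(b)] Let $\gamma_i$ be minimal unit speed geodesics that converge to a geodesic from $z$ to $z'\neq z$, along which $f$ is concave. Then
\[
df_i(\dot\gamma_i(0))\geq\frac{f(z')-f(z)}{|zz'|}-o(1).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Along any unit speed geodesic we have
\[
t\,df_i(\dot\gamma_i(0))\geq f_i(\gamma_i(t))-f_i(\gamma_i(0))-\lambda t^2/2 .
\]
Divide by $t$, take the limit in $i$, and let $t\to0$. This gives (b). For (a), use the geodesic in the direction of $-\nabla f_i$.
\end{proof}

We need two kinds of concave functions. First, near every point of $Y$ there is a strictly concave function with its maximum at that point \cite{Per}, \cite[\S\,4]{Kap}; see also \cite[\S\,3.4]{Fuj}. It is a finite minimum of finite sums of functions $\varphi\circ d_q$, with $\varphi$ smooth, increasing and concave and with $q$ away from the given point. So it is liftable. Second, there is the usual exhaustion function.

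\begin{lem}\label{lem:busemann}
Suppose $Y$ is non-compact.
\begin{enumerate}
\item[(a)] There is a concave $1$-Lipschitz function $b$ on $Y$, with a sharp lift, such that $b(y)=0$ and $b(z)/|yz|\to-1$ as $z\to\infty$.
\item[(b)] If $Y$ contains no line, its isometry group has bounded orbits.
\end{enumerate}
Part (b) holds for every proper Alexandrov space of non-negative curvature.
\end{lem}
\begin{proof}
Let $t_j=|yz_j|\to\infty$. After passing to a subsequence, geodesics $\gamma_j$ from $y$ to $z_j$ converge to a ray $\gamma$. By triangle comparison,
\begin{equation}\label{eq:ray}
|z_j\gamma(t_j)|\leq t_j\,|\gamma_j(1)\gamma(1)|=o(t_j).
\end{equation}

(a) Put $b(z)=\inf_\gamma\lim_{t\to\infty}(|z\gamma(t)|-t)$, where $\gamma$ runs over all rays from $y$. This function is concave, and its asymptotics follow from \eqref{eq:ray}. On a ball of radius $R$, it is uniformly approximated by finite minima of functions $d_{\gamma(t)}-t$ with $t$ large. These have lifts with Hessian at most $1/(t-R)+o(1)$. A diagonal argument gives a sharp lift.

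(b) Suppose that $z_j=g_jy$ for isometries $g_j$. By \eqref{eq:ray}, the comparison angle at $z_j$ between $y$ and $\gamma(2t_j)$ tends to $\pi$. By monotonicity, so do the comparison angles of all shorter hinges. The translates of these hinges by $g_j^{-1}$ therefore subconverge to a line.
\end{proof}

Finally, we use two facts on critical points of distance functions \cite{Gromov,Cheeger}.
\begin{enumerate}
\item[(C1)] If $d_z$ has no critical point at a distance in $(\delta,r]$, then $\bar B(z,r')\subset\bar B(z,r)$ is trivial for $\delta<r'\leq r$. For $\delta=0$, these balls are discs.
\item[(C2)] Suppose $\diam M_i=1$. If $c_i'$ is critical for $d_{z_i}$ and $|z_ic_i'|=o(|z_ic_i|)$, then minimal geodesics from $z_i$ to $c_i$ and to $c_i'$ make an angle of at least $\pi/2-o(1)$.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:torsion}}\label{sec:geometry}
Suppose the theorem fails. Then there are manifolds $M_i$ of diameter $1$ with $\sec\geq-o(1)$, and quotients $A_i$ of $\pi_1M_i$, such that the least prime factor of $|A_i|$ tends to infinity and no $M_i$ is cyclotomic. We fix such a sequence.

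\subsection{Pieces and their covers}
\begin{defn}
A \textbf{zoom} is a sequence of points $x_i\in M_i$ and scales $\delta_i\in(0,1]$ with the following property. After rescaling $M_i$ by $1/\delta_i$, for every constant $R$, the function $d_{x_i}$ has no critical point at a distance in $(1,R]$. The \textbf{piece} of the zoom is the rescaled ball $\bar B(x_i,2)$.
\end{defn}

Any points together with $\delta_i=1$ form a zoom, whose piece is $M_i$. We call it the initial zoom. When discussing a zoom, we use the rescaled metrics and write $(Y,y)$ for their limit.

We first replace the piece by a smooth domain $W_i$. If $Y$ is compact, the piece is $M_i$, and we put $W_i=M_i$, $b=b_i=0$ and $c=1$. Otherwise, take $b$ and its sharp lift $b_i$ from Lemma~\ref{lem:busemann}. For a large constant $c$, put
\[
W_i=\{z\in\bar B(x_i,2c)\mid b_i(z)\geq-c\}.
\]
Its boundary lies inside the annulus $c/2\leq d_{x_i}\leq2c$. Let $\xi$ be the direction of any minimal geodesic from a point of this annulus to $x_i$. By Lemma~\ref{lem:lift}, $|\nabla b_i|\leq1+o(1)$, while $db_i(\xi)$ is as close to $1$ as we wish if $c$ is large. So we may assume that
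\begin{equation}\label{eq:radial}
|\nabla b_i-\xi|\leq\tfrac1{10}.
\end{equation}
The flow of $\nabla b_i$ thus crosses each distance sphere in the annulus once, and it crosses $\partial W_i$ once. Hence $\bar B(x_i,c/2)\subset W_i$ is trivial. By (C1), so is the inclusion of the piece in $W_i$. This remains true if we decrease $c$ slightly or add constants of size $o(1)$ to $b_i$, and we allow such changes below.

\begin{prop}\label{prop:cover}
For each $\rho>0$, there is a cover of $W_i$ by a constant number of subpolyhedra $U_\alpha$ of diameter less than $\rho$ with the following property. For each non-empty intersection $U_I$ there are points $x_I\in M_i$, numbers $0\leq\delta_I=o(1)$ and a constant $r_I>0$ such that:
\begin{enumerate}
\item[(a)] $\bar B(x_I,r_I)\subset U_I$ is a trivial inclusion.
\item[(b)] $d_{x_I}$ has no critical point at a distance in $(\delta_I,r_I]$.
\item[(c)] If $\delta_I>0$ and $|z_ix_I|=O(\delta_I)$, then $d_{z_i}$ has a critical point $c_i$ with $\delta_I/2\leq|z_ic_i|=o(1)$.
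\end{enumerate}
\end{prop}
Here $U_\alpha$, $x_I$ and $\delta_I$ depend on $i$.

\begin{proof}
\emph{The cover.} Put $f_0=b+c$. We cover the compact set $\{f_0\geq0\}\subset Y$ by finitely many sets $\{f_\alpha>0\}$, where each $f_\alpha$ is strictly concave and liftable. We choose $f_\alpha$ to be defined on a ball $B(y_\alpha,3\rho_\alpha)$ with $\rho_\alpha<\rho/3$, and such that $\{f_\alpha\geq0\}$ is a compact subset of $B(y_\alpha,\rho_\alpha)$. For a non-empty set $I$ of indices, let
\[
f_I=\min(f_0,\ f_\alpha\mid\alpha\in I),\qquad D_I=\{f_I\geq0\}.
\]
Each $D_I$ contains every minimal geodesic between two of its points. After subtracting a small constant from all the functions, we may assume that each $D_I$ is empty or contains a point with $f_I>0$.

Choose lifts $f_{\alpha,i}$, put $f_{0,i}=b_i+c$, and let $U_\alpha=W_i\cap\{f_{\alpha,i}\geq0\}$. These sets cover $W_i$. By adding constants of size $o(1)$, we make all the zero sets regular and mutually transverse. The $U_\alpha$ are then subcomplexes of a smooth triangulation. If $D_I$ is empty, so is $U_I$.

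Now fix $I$ with $D_I\neq\emptyset$, and pick $\beta\in I$. For small $\varepsilon>0$, the function $g=f_I+\varepsilon f_\beta$ is strictly concave and liftable, and its unique maximum point $y_I$ on $D_I$ satisfies $f_I(y_I)>0$.

Choose $r=r_I$ so small that $f_I>0$ on $\bar B(y_I,2r)$. As $Y$ has a tangent cone at $y_I$, we may also assume that each $z$ with $0<|y_Iz|\leq r$ has a point $z'$ for which the comparison angle at $z$ between $y_I$ and $z'$ exceeds $3\pi/4$. Angle comparison in $M_i$ then gives:
\begin{itemize}
\item[($*$)] If $z_i\to y_I$, then at points whose distance from $z_i$ is at most $r$ and bounded away from $0$, any two minimal geodesics to $z_i$ make an acute angle.
\end{itemize}

\emph{The centre.} For $z\in M_i$, let $\delta(z)$ be the largest distance $\leq r$ from $z$ to a critical point of $d_z$. Put $\delta(z)=0$ if there is no such point. By ($*$), $\delta(z_i)\to0$ whenever $z_i\to y_I$.

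Start with any such sequence. Whenever there is a point $z'$ with $|zz'|\leq\sqrt{\delta(z)}$ and $\delta(z')<\delta(z)/2$, replace $z$ by $z'$. This process stops, because the non-zero values of $\delta$ are at least the injectivity radius of $M_i$. The total displacement is at most $4\sqrt{\delta(z_i)}=o(1)$. Let $x_I$ be the final point and $\delta_I=\delta(x_I)$. Then (b) holds. So does (c), since $O(\delta_I)\leq\sqrt{\delta_I}$.

\emph{The trivial inclusion.} Let $g_i$ be a lift of $g$. At a point $z\in U_I\setminus B(x_I,r/2)$, consider the following conditions on a tangent vector $V$:
\begin{itemize}
\item $dg_i(V)>0$;
\item $df_{\alpha,i}(V)>0$ for each $\alpha\in I\cup\{0\}$ with $f_{\alpha,i}(z)=0$;
\item if $|zx_I|\leq r$, then $V$ makes an acute angle with all minimal geodesics to $x_I$.
\end{itemize}
By Lemma~\ref{lem:lift}(b) and ($*$), the direction of a minimal geodesic to $x_I$ satisfies them. The conditions are convex in $V$ and open in $(z,V)$. So a partition of unity yields a smooth vector field that satisfies them everywhere.

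Along its flow, $g_i$ increases at a rate bounded below. Hence every trajectory enters through $\partial U_I$ and reaches $\bar B(x_I,r/2)$ in finite time. It meets $\partial U_I$ and each sphere of radius in $[r/2,r]$ exactly once. The closure of $U_I\setminus\bar B(x_I,r/2)$ is therefore a product $S\times[0,2]$, in which $S\times[0,1]$ is the part inside $\bar B(x_I,r)$. This proves (a).
\end{proof}

If $\delta_I=0$, then $U_I$ is a disc. Otherwise, the points $x_I$ and the scales $\delta_I\delta_i$ form a new zoom, whose piece is trivially included in $U_I$. We call any zoom obtained in this way a \emph{child} of the given one.

\begin{lem}\label{lem:depth}
Starting from the initial zoom, one can pass to a child at most $2n$ times.
\end{lem}
\begin{proof}
We use the original metrics. Consider successive children with scales $1=\delta^0\gg\delta^1\gg\dots\gg\delta^s$, and let $z$ be the centre of the last one. It lies within $O(\delta^j)$ of the $j$-th centre. By Proposition~\ref{prop:cover}(c), $d_z$ has critical points $c^1,\dots,c^s$ with $\delta^j/2\leq|zc^j|=o(\delta^{j-1})$. By (C2), their directions at $z$ converge to $s$ unit vectors in $\RR^n$ with pairwise non-positive inner products. So $s\leq2n$.
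\end{proof}

\subsection{Short loops}
Fix a zoom, and let $H_i\subset A_i$ be the holonomy group of its piece. A sequence of loops is \emph{short} if the loops have length $o(1)$ and stay at a bounded distance from $x_i$.

\begin{lem}\label{lem:short}
There are subgroups $A_i'\subset H_i$ such that every non-empty $U_I$, in every cover as above, has holonomy group $A_i'$. Short loops have holonomy in $A_i'$.
\end{lem}
\begin{proof}
Let $a$ be the holonomy of a short loop, and fix a non-empty $U_J$. In the covering space of $M_i$ with group $A_i$, the element $a$ moves some point $\tilde z$ by $o(1)$. Choose a point $\tilde x$ over $x_J$ at a bounded distance from $\tilde z$.

For every constant $N$, the points $\tilde x,a\tilde x,\dots,a^N\tilde x$ lie in a ball around $\tilde z$ whose radius does not depend on $N$. If $N$ is large, the Bishop--Gromov inequality shows that two of them are closer than $r_J$. So $a^j$ is the holonomy of a loop in $\bar B(x_J,r_J)$ for some $0<j\leq N$. As $j$ is prime to $|A_i|$, the element $a$ itself lies in the holonomy group of $U_J$.

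By (C1), the holonomy group of each $U_I$ is generated by loops of length at most $5\delta_I$. So it is contained in that of $U_J$. By symmetry, the two agree.
\end{proof}

\subsection{Fibration over a torus}
In this subsection and the next, we assume that $A_i'\neq H_i$.

\begin{prop}\label{prop:bundle}
There are a flat torus $T=\RR^k/\Lambda$ with $k\geq1$ and, for large $c$, smooth fibre bundles $p_i\colon W_i\to T$ with connected fibres $F_i$. The maps $p_i$ converge uniformly to a $1$-Lipschitz map. The holonomy $\pi_1W_i\to H_i/A_i'$ factors through $p_{i*}\colon\pi_1W_i\to\Lambda$.
\end{prop}
\begin{proof}
\emph{The torus.} Let $\hat M_i\to M_i$ be the cover with group $A_i/A_i'$, based over $x_i$, and let $(\hat Y,\hat y)$ be its limit. Let $\Lambda$ be the group of sequences $(a_i)$ of deck transformations that move the base point by a bounded amount, modulo the ultrafilter. This group is abelian. It is torsion-free, because the prime factors of $|A_i|$ tend to infinity. It is non-trivial, because $H_i$ is generated by loops of length at most $5$.

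By Lemma~\ref{lem:short}, over each bounded region the displacement of non-trivial deck transformations is bounded away from zero. So $\Lambda$ acts freely and properly discontinuously on $\hat Y$, with quotient $Y$.

By the splitting theorem, $\hat Y=\RR^e\times Z_0$, where $Z_0$ contains no line, and isometries respect this splitting. By Lemma~\ref{lem:busemann}(b), the orbits in $Z_0$ are bounded. So $\Lambda$ acts properly on $\RR^e$. Being abelian and torsion-free, it acts as a lattice of translations on some invariant affine subspace \cite[\S\,3.2]{Wolf}. Thus $\hat Y=\RR^k\times Z$, where $\Lambda$ acts as a lattice on $\RR^k$ and with bounded orbits on $Z$. Projection gives a $1$-Lipschitz map $u\colon Y\to T$ that is affine along geodesics.

\emph{Lifting $u$.} By local averaging in $T$, we find continuous maps $v_i$ to $T$, defined on balls around $x_i$ of radii tending to infinity, that converge uniformly to $u$. Let $\theta$ be a linear form on $\RR^k$ of norm $1$. The function $f=\theta\circ v_i$ is defined locally, up to a constant. For a constant $t>0$, put
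\[
f^t(z)=\inf_\gamma\Big(f(\gamma(0))+\frac{\operatorname{length}(\gamma)^2}{2t}\Big).
\]
Here $\gamma$ runs over paths of length at most $2t$ that end at $z$, and $f$ is continued along $\gamma$.

Along such a path of length $l$, the function $f$ changes by at most $l+o(1)$. Paths that follow the factor $\RR^k$ in the direction dual to $\theta$ attain this bound. So $f^t=f-t/2+o(1)$, and the minimizers are geodesics of length $t+o(1)$. Vary a minimizer by a parallel field, multiplied by the linear function that vanishes at its initial point. The second variation formula gives $\Hess f^t\leq1/t+o(1)$ in the barrier sense.

Now smooth $f^t+t/2$, and let $t\to\infty$ slowly. Both operations commute with adding constants to $f$. We obtain closed $1$-forms $\omega_\theta$, with the same periods as $\theta\circ v_i$, whose local primitives are sharp lifts of $\theta\circ u$. By scaling, $\omega_\theta$ is defined for all $\theta$.

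If $\sum a_j\theta_j=0$ with $a_j\geq0$, then $\sum a_j\omega_{\theta_j}=o(1)$ by Lemma~\ref{lem:lift}(a). So $\omega_\theta$ is linear in $\theta$ up to $o(1)$. The primitives for a basis of the dual lattice define smooth maps $p_i$ to $T$. These converge to $u$ and satisfy $\theta\circ dp_i=\omega_\theta+o(1)$. Applying Lemma~\ref{lem:lift}(b) to $\theta$ and to $-\theta$, we find
\begin{equation}\label{eq:dp}
dp_i(\dot\gamma_i(0))\longrightarrow(u\circ\gamma)'
\end{equation}
whenever minimal geodesics $\gamma_i$ converge to a non-constant geodesic $\gamma$. Taking $\gamma$ along $\RR^k$, and using Lemma~\ref{lem:lift}(a), we obtain
\begin{equation}\label{eq:submersion}
|\theta\circ dp_i|=|\theta|+o(1).
\end{equation}
In particular, $p_i$ is a submersion.

\emph{The boundary.} Suppose $Y$ is non-compact. A minimal geodesic of length $l$ that ends at $y$ lifts to a shortest path to the orbit $\Lambda\hat y$. Let $l_1$ and $l_2$ be the lengths of its components in $\RR^k$ and $Z$. Let $D$ bound the diameters of $T$ and of the projection of $\Lambda\hat y$ to $Z$. Then $l_1^2+l_2^2\leq D^2+(l_2+D)^2$, so $l_1/l\to0$ as $l\to\infty$. By \eqref{eq:radial}, \eqref{eq:dp} and \eqref{eq:submersion}, we have for large $c$
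\begin{equation}\label{eq:boundary}
|dp_i(\nabla b_i)|\leq\tfrac14\quad\text{and}\quad|\nabla b_i|\geq\tfrac9{10}\qquad\text{on }\partial W_i.
\end{equation}
In view of \eqref{eq:submersion}, $\nabla b_i$ is therefore not orthogonal to $\ker dp_i$. So $p_i$ is also a submersion on $\partial W_i$. By Ehresmann's theorem, $p_i\colon W_i\to T$ is a fibre bundle.

\emph{Holonomy.} Sequences that represent a basis of $\Lambda$ define homomorphisms $\epsilon_i\colon\Lambda\to A_i/A_i'$ with $(\epsilon_i(a))=a$. Consider loops of bounded length at $x_i$, with holonomy $a_i$ modulo $A_i'$, and put $a=(a_i)$. Their lifts converge to a path from $\hat y$ to $a\hat y$. So $p_i$ maps them to the class $a\in\Lambda=\pi_1T$.

Such loops generate $\pi_1W_i$, which is also the fundamental group of any larger ball of constant radius. They also realize each basis element of $\Lambda$. Hence the holonomy modulo $A_i'$ is $\epsilon_i\circ p_{i*}$. Moreover $p_{i*}$ is onto, so the fibres are connected.
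\end{proof}

\subsection{The monodromy}
\begin{prop}\label{prop:monodromy}
Suppose the Betti numbers of $F_i$ are bounded. Then for each $a\in\Lambda$, the eigenvalues of the monodromy of $a$ on $H_*(F_i;\CC)$ are roots of unity of bounded order.
\end{prop}
\begin{proof}
Let $\psi_i\colon\Lambda\to\CC^\times$ be a joint eigenvalue of the action on $H^*(F_i;\CC)$. Write $|\psi_i|=e^{\theta_i}$, with $\theta_i$ a linear form. We claim that $\theta_i\to0$.

Let $\mathcal L$ be the flat line bundle on $T$ with monodromy $\psi_i^{-1}$. In the Serre spectral sequence for $H^*(W_i;p_i^*\mathcal L)$, row $j$ vanishes unless $\psi_i$ occurs in $H^j(F_i;\CC)$. For the least $j$ for which it occurs, $E_2^{0,j}$ is non-zero and survives. So
\begin{equation}\label{eq:nonzero}
H^*(W_i;p_i^*\mathcal L)\neq0 .
\end{equation}
Give $\mathcal L$ a metric for which parallel transport along a path multiplies norms by $\exp(-\int\theta_i)$.

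Suppose that $|\theta_i|$ is bounded away from zero. Let $\theta=-\lim\theta_i/|\theta_i|$, and consider the vector field
\[
V=\omega_\theta^\sharp+\tfrac12\nabla b_i .
\]
By \eqref{eq:boundary} it points inwards along $\partial W_i$. So its flow $\Phi_s$ maps $W_i$ to itself for all $s\geq0$. As both lifts are sharp, $|d\Phi_s|\leq e^{\varepsilon_is}$ with $\varepsilon_i\to0$. By \eqref{eq:submersion}, we have $-\theta_i(dp_i(V))\geq|\theta_i|/3$ everywhere.

Pull back a closed form with values in $p_i^*\mathcal L$ by $\Phi_s$, and transport its values back along the flow lines. This does not change its cohomology class. It multiplies its supremum norm by at most $\exp((n\varepsilon_i-|\theta_i|/3)s)$, which tends to $0$ as $s\to\infty$. So all its periods vanish. This contradicts \eqref{eq:nonzero} and proves the claim.

The characteristic polynomial of the monodromy of $a$ is thus an integer polynomial of bounded degree, all of whose roots have modulus $1+o(1)$. Its coefficients are bounded, so it does not depend on $i$. Its roots therefore have modulus $1$, and they are roots of unity by Kronecker's theorem.
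\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Consider the initial zoom and all its descendants. We show that each of their pieces has bounded Betti numbers and is cyclotomic. For the initial zoom, this contradicts the choice of $M_i$.

By Lemma~\ref{lem:depth}, we may assume the claim for all children of a given zoom. It then holds for all non-empty $U_I$ in any cover as in Proposition~\ref{prop:cover}, since it is clear for discs. By Mayer--Vietoris, every union of sets $U_\alpha$ has bounded Betti numbers. In particular, this holds for $W_i$.

If $A_i'=H_i$, then $W_i$ is cyclotomic by Lemma~\ref{lem:short} and (T2).

Suppose now that $A_i'\neq H_i$. Choose $c$ as in Proposition~\ref{prop:bundle}, and choose $\rho$ less than half the injectivity radius of $T$. Let $K$ be the union of those $U_\alpha$ that meet a fibre $F_i$. Then $F_i\subset K\subset p_i^{-1}(\Delta)$ for a disc $\Delta\subset T$. So the homology of $F_i$, with coefficients in any $\chi$, is a retract of that of $K$. This has two consequences:
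\begin{enumerate}
\item[(i)] $F_i$ has bounded Betti numbers, so Proposition~\ref{prop:monodromy} applies.
\item[(ii)] $F_i$ is $\chi$-acyclic whenever $\chi$ is non-trivial on $A_i'$.
\end{enumerate}

Let $\chi$ be non-trivial on $H_i$. If it is non-trivial on $A_i'$, then (ii) and $k$ applications of (T3) show that $W_i$ is $\chi$-acyclic with torsion $1$.

Otherwise, $\chi$ defines a non-trivial character of $\Lambda$. Its value on some member of a fixed basis is a root of unity whose order tends to infinity. By (i) and (T3), the restriction of the bundle to the corresponding circle is $\chi$-acyclic. If $k\geq2$, further applications of (T3) again show that $W_i$ is $\chi$-acyclic with torsion $1$. So $W_i$ is cyclotomic when $k\geq2$.

It remains to treat $k=1$, with $\chi$ trivial on $A_i'$. Let $\phi$ be the monodromy diffeomorphism, and let $g\in H_i/A_i'$ be the image of the generator of $\Lambda$. By (T3), $\tau(W_i,\chi)=|\zeta_\phi(\chi(g))|$, where
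\[
\zeta_\phi(t)=\prod_j\det\big(1-t\phi_*\mid H_j(F_i;\QQ)\big)^{(-1)^j}=\exp\Big(-\sum_{s\geq1}L(\phi^s)\frac{t^s}{s}\Big)
\]
and $L$ denotes the Lefschetz number. By (i), $\zeta_\phi$ is a product of factors $(1-t^d)^{\pm1}$ with $d$ bounded. If $A_i'=1$, then each $g^d$ generates $H_i$, so $W_i$ is cyclotomic.

If $A_i'\neq1$, we show that $\zeta_\phi=1$. The holonomy of $F_i$ lies in $A_i'$ and is preserved by $\phi$. So $\phi^s$ lifts to an equivariant map of the associated $A_i'$-cover of $F_i$. Let $\lambda\in\ZZ[A_i']$ be the alternating sum of the traces of a cellular approximation on the free chain modules. By (ii), every non-trivial character of $A_i'$ vanishes on $\lambda$. So $\lambda$ is a multiple of the sum of all group elements, and its augmentation $L(\phi^s)$ is divisible by $|A_i'|$. On the other hand, by (i), $|L(\phi^s)|$ is at most the total Betti number of $F_i$, which is less than $|A_i'|$. So $L(\phi^s)=0$ for all $s$. Hence $W_i$ has torsion $1$ for every $\chi$ that is non-trivial on $H_i$, and it is cyclotomic.
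\end{proof}

\section{Proof of Theorem~\ref{thm:linear}}\label{sec:linear}

\subsection{Lens spaces}
Write $n=2d-1$, and let $A=\langle g\rangle$ have odd order $m>1$. For $r\in(\ZZ/m)^\times$, let $V_r$ be the plane on which $g^r$ acts by rotation through $2\pi/m$. These real representations are classified by the class of $r$ in $U:=(\ZZ/m)^\times/\pm1$. We use the following classical facts \cite[\S\,12]{Milnor}, \cite{Cohen}, \cite[\S\,14E]{Wall}.
\begin{enumerate}
\item[(L1)] A homotopy $n$-sphere with a smooth free $A$-action is $A$-homotopy equivalent to some $S(V_{s_1}\oplus\dots\oplus V_{s_d})$.
\item[(L2)] The degrees of $A$-maps $S(\bigoplus V_{s_j})\to S(\bigoplus V_{s_j'})$ are the integers congruent to $\prod s_j/\prod s_j'$ modulo $m$. Maps of degree $\pm1$ are $A$-homotopy equivalences.
\item[(L3)] The torsion of $S(\bigoplus V_{s_j})/A$ at $\chi\neq1$ is $\prod|1-\chi(g^{s_j})|$.
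\item[(L4)] (Franz) If $e\colon U\to\ZZ$ satisfies $\sum e(r)=0$ and $\prod_r|1-\chi(g^r)|^{e(r)}=1$ for all $\chi\neq1$, then $e=0$.
\end{enumerate}
For a finite group $G$, we write $N_G\in\ZZ[G]$ for the sum of its elements.

\begin{lem}\label{lem:augmentation}
Let $\Sigma$ and $s_1,\dots,s_d$ be as in (L1). Suppose that $e\colon U\to\ZZ$ satisfies $\tau(\Sigma/A,\chi)=\prod_r|1-\chi(g^r)|^{e(r)}$ for all $\chi\neq1$. Then $\sum e(r)=d$, and $\prod r^{e(r)}=\prod s_j$ in $U$.
\end{lem}
\begin{proof}
By (T4) and (L3), there is a unit $u\in\ZZ[A]$ with
\[
\prod_r|1-\chi(g^r)|^{e(r)}=|\chi(u)|\prod_j|1-\chi(g^{s_j})|\qquad\text{for all }\chi\neq1 .
\]
Take the product over all $\chi$ of some prime order $p$. This gives $p^{\sum e(r)}=p^d$, which is the first claim.

For a positive integer $r$ prime to $m$, the element $u_r=1+g+\dots+g^{r-1}$ is a unit in $\ZZ[A]/N_A$, with augmentation $r\in\ZZ/m$. So $v=u\prod u_{s_j}\prod u_r^{-e(r)}$ is a unit in this ring, and $|\chi(v)|=1$ for all $\chi\neq1$. Write $v=\sum c_aa$. By Parseval's identity,
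\[
m-1=m\sum_ac_a^2-\Big(\sum_ac_a\Big)^2=\sum_{\{a,a'\}}(c_a-c_{a'})^2 .
\]
Hence all coefficients but one are equal, and the remaining one differs from them by $\pm1$. So $v$ is a group element up to sign. Its augmentation is $\pm1$, which is the second claim.
\end{proof}

\subsection{Invariance}
\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $C(n)\geq2$ as in Theorem~\ref{thm:torsion}. We may assume that $A\neq1$. Applying that theorem to $\Sigma/A$, we obtain a function $e$ as in Lemma~\ref{lem:augmentation}.

Let $G\subset U$ be the image of the conjugation action of $\Gamma$ on $A$. Each $\nu\in G$ is induced by a diffeomorphism of $\Sigma/A$. So $\tau(\Sigma/A,\chi^\nu)=\tau(\Sigma/A,\chi)$ for all $\chi\neq1$. By (L4), $e$ is constant on the cosets of $G$.

Let $r$ run over coset representatives, and put $t=\sum e(r)$, $a=\prod r^{e(r)}$ and $\kappa=\prod_{\nu\in G}\nu$. By Lemma~\ref{lem:augmentation}, $d=t|G|$ and $\prod s_j=\kappa^ta^{|G|}$ in $U$. In particular, $t\geq1$. The representation
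\[
V=\bigoplus_{\nu\in G}V_{a\nu}\ \oplus\ \bigoplus_{\nu\in G}V_\nu^{\oplus(t-1)}
\]
is $\Gamma$-invariant. It has $d$ summands, and the product of their indices is $\kappa^ta^{|G|}$. By (L2), its sphere is $A$-homotopy equivalent to $\Sigma$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:examples}
Let $q$ be an odd prime factor of $d=(n+1)/2$. Fix a prime $\ell>C(n)$ with $\ell\equiv1\bmod q^2$, and a primitive $\ell$-th root of unity $\zeta$. Let $\sigma$ be an automorphism of $\QQ(\zeta)$ of order $q$. Write $K$ for its fixed field and $\Tr$ for the trace to $K$.

\begin{lem}\label{lem:primes}
For infinitely many primes $p$, there are a unit $w\in\mathcal O_K$ and a positive integer $r$ such that $w\equiv r\bmod pq$ and $r\equiv1\bmod q$, and such that $r$ is not a $q$-th power modulo $p$.
\end{lem}
\begin{proof}
The field $K$ contains a cyclic extension $K_0$ of $\QQ$ of degree $q$, which is totally real. Its units modulo $q$-th powers form a non-zero $\mathbb F_q$-vector space. As the Galois group is a $q$-group, it fixes a non-zero class. Let $w_0$ be a unit in this class.

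Put $E=K_0(\mu_q)$. The unit $w_0$ is not a $q$-th power in $E$, since $[E:K_0]$ is prime to $q$. Also $\mu_{q^2}\not\subset E$, since $q$ is unramified in $K_0$. So $E(w_0^{1/q})$ and $E(\mu_{q^2})$ are cyclic of degree $q$ over $E$. By Chebotarev's theorem, the primes of $E$ that split in one of them have density at most $2/q<1$. Hence infinitely many unramified primes $\mathfrak P$ of degree one split in neither.

The rational prime $p$ under such a $\mathfrak P$ splits completely in $E$. It satisfies $q\mid p-1$ and $q^2\nmid p-1$. Moreover, $w_0^{(p-1)/q}\equiv\omega\bmod\mathfrak P$ for an integer $\omega$ of order $q$ modulo $p$. The conjugates of $w_0$ differ from $w_0$ by $q$-th powers of units, so they satisfy the same congruence. Therefore $w_0^{(p-1)/q}\equiv\omega\bmod p$.

The order $t$ of $(\mathcal O_{K_0}/q)^\times$ is prime to $q$. Put $w=w_0^{t(p-1)/q}$. Choose $r>0$ with $r\equiv\omega^t\bmod p$ and $r\equiv1\bmod q$. Then $w\equiv r\bmod pq$. As $r$ has order $q$ modulo $p$ and $q^2\nmid p-1$, it is not a $q$-th power.
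\end{proof}

Fix such a prime $p>\ell$. Let $B=\langle x\rangle$ be cyclic of order $pq^2$. Let $x$ act on $C_\ell=\langle\zeta\rangle$ by $\sigma$, and put
\[
\Gamma=C_\ell\rtimes B\cong C_p\times(C_\ell\rtimes C_{q^2}).
\]
The normal cyclic subgroup $C_\ell\times\langle x^q\rangle$ has index $q$ and contains all elements of prime order. Inducing a faithful character from it thus gives a free action of $\Gamma$ on $S(\CC^q)$. The sum $V^0$ of $d/q$ copies defines a round space form $X_0=S(V^0)/\Gamma$ of dimension $n$.

\begin{lem}\label{lem:unit}
There is an element $y\in\ZZ[\Gamma]$ that is a unit modulo $N_\Gamma$, and whose augmentation $s$ is not a $q$-th power modulo $p$.
\end{lem}
\begin{proof}
The powers $\zeta,\dots,\zeta^{\ell-1}$ form a normal integral basis, so $\Tr\colon\ZZ[\zeta]\to\mathcal O_K$ is onto. Choose $\beta\in\ZZ[\zeta]$ with $\Tr\beta=(w-r)/pq$, and lift it to $\tilde\beta\in\ZZ[C_\ell]$. Put
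\[
y=(1+x+\dots+x^{r-1})+\tilde\beta N_B .
\]
Its augmentation is congruent to $r$ modulo $p$. It suffices to show that the determinant of $y$ is an algebraic unit on each non-trivial irreducible complex representation. For then multiplication by $y$ has determinant $\pm1$ on the lattice $\ZZ[\Gamma]/N_\Gamma$.

If the representation has no $B$-fixed vectors, then $N_B$ acts as zero. The eigenvalues of $y$ are then of the form $(\lambda^r-1)/(\lambda-1)$, with $\lambda\neq1$ a $pq^2$-th root of unity. These are units, as $r$ is prime to $pq$.

The remaining representations occur in $\CC[\Gamma/B]$. So they are of the form $\QQ(\zeta)\otimes_K\CC$, for the various embeddings of $K$. On $\QQ(\zeta)$, the element $x$ acts as $\sigma$. Since $r\equiv1\bmod q$, the element $y$ acts as
\[
z\mapsto z+\Big(\frac{r-1}q+pq\beta\Big)\Tr z .
\]
The determinant of this map over $K$ is $1+(r-1)+pq\Tr\beta=w$.
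\end{proof}

\begin{prop}\label{prop:manifold}
There are a spherical space form $\Sigma/\Gamma$ of dimension $n$ and a $\Gamma$-map $\Sigma\to S(V^0)$ of degree $s$.
\end{prop}
\begin{proof}
Remove an open disc from $X_0$ to obtain $X'$. The universal cover of $X'$ is a sphere with $|\Gamma|$ discs removed. So $\pi_{n-1}X'\cong\ZZ[\Gamma]/N_\Gamma$, generated by the boundary sphere $\partial$. Attach an $n$-cell to $X'$ along $y\partial$, and call the result $X$.

The boundary map $\ZZ[\Gamma]\to\ZZ[\Gamma]/N_\Gamma$, $z\mapsto zy$, is onto with kernel $\ZZ N_\Gamma$. Hence the universal cover of $X$ is homotopy equivalent to $S^n$, and $X$ is an oriented finite Poincar\'e complex. The identity of $X'$ extends to a map $X\to X_0$ that sends the new cell to $y$ times the old one. Since $N_\Gamma y=sN_\Gamma$, it has degree $s$ on universal covers.

It remains to replace $X$ by a manifold, which we do as in \cite{MTW}. The obstruction to reducing the Spivak fibration to a vector bundle lies in $[X,B(G/O)]$. This is a generalized cohomology group. So, by transfer, the obstruction is detected on the covers that correspond to the Sylow subgroups of $\Gamma$ and to the trivial subgroup. These subgroups are cyclic. The covers are therefore homotopy equivalent to lens spaces or spheres, and the obstruction vanishes.

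Thus $X$ has a smooth normal invariant. Its surgery obstruction lies in $L^h_n(\ZZ[\Gamma])$. By Bak's theorem \cite{Bak}, this group vanishes when $n$ and $|\Gamma|$ are odd. As $n\geq5$, the complex $X$ is homotopy equivalent to a closed smooth manifold \cite{Wall}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M=\Sigma/\Gamma$ be as in Proposition~\ref{prop:manifold}. The space form $X_0$ proves (a), and there are infinitely many choices of $p$.

Suppose that $M$ is homotopy equivalent to an almost non-negatively curved manifold. That manifold is again a space form of dimension $n$. Apply Theorem~\ref{thm:linear} to it, with $A=C_p\times C_\ell$. We obtain a $\Gamma$-invariant representation $V$ of $A$ and an $A$-map $S(V)\to S(V^0)$ of degree $\pm s$. The restriction of $V^0$ to $A$ is $\Gamma$-invariant as well.

The group $\Gamma$ acts on $A$ through a subgroup of $(\ZZ/p\ell)^\times$ of order $q$, whose elements are congruent to $1$ modulo $p$. This subgroup acts freely on $U$. So the summands $V_{s_j}$ of an invariant representation fall into sets of $q$, within each of which the indices agree modulo $p$ up to sign. The product of all indices is thus a $q$-th power modulo $p$; the signs do not matter, as $q$ is odd. This holds for both $V$ and $V^0$. By (L2), $s$ is a $q$-th power modulo $p$, contrary to Lemma~\ref{lem:unit}.

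Finally, a complete non-negatively curved manifold is homotopy equivalent to its soul \cite{CG}. The soul is closed and non-negatively curved, so it is not homotopy equivalent to $M$.
\end{proof}

\begin{thebibliography}{MTW76}
\bibitem[Bak75]{Bak} A.~Bak, \emph{Odd dimension surgery groups of odd torsion groups vanish}, Topology 14 (1975).
\bibitem[BBI01]{BBI} D.~Burago, Yu.~Burago and S.~Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.
\bibitem[CG72]{CG} J.~Cheeger and D.~Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).
\bibitem[Cha74]{Chapman} T.~A.~Chapman, \emph{Topological invariance of Whitehead torsion}, Amer. J. Math. 96 (1974).
\bibitem[Che91]{Cheeger} J.~Cheeger, \emph{Critical points of distance functions and applications to geometry}, in: Lecture Notes in Math. 1504, Springer, 1991.
\bibitem[Coh73]{Cohen} M.~M.~Cohen, \emph{A course in simple-homotopy theory}, Springer, 1973.
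\bibitem[Cyc]{Pinch} \emph{Cyclic quotients and Berger's uniform pinching problem}, arXiv:2612.43742.
\bibitem[Fuj20]{Fuj} T.~Fujioka, \emph{Application of good coverings to collapsing Alexandrov spaces}, arXiv:2010.02520.
\bibitem[Gro81]{Gromov} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981).
\bibitem[GW79]{GW} R.~E.~Greene and H.~Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem[GZ17]{GZ} D.~Gonz\'alez-\'Alvaro and M.~Zibrowius, \emph{The stable converse soul question for positively curved homogeneous spaces}, arXiv:1707.04711.
\bibitem[Ham14]{Ham} I.~Hambleton, \emph{Topological spherical space forms}, arXiv:1412.8187.
\bibitem[HZ21]{HZ} T.~Hemmert and M.~Zibrowius, \emph{The Witt rings of many flag varieties are exterior algebras}, arXiv preprint, 2021.
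\bibitem[Kap02]{Kap} V.~Kapovitch, \emph{Regularity of limits of noncollapsing sequences of manifolds}, Geom. Funct. Anal. 12 (2002).
\bibitem[KPT10]{KPT} V.~Kapovitch, A.~Petrunin and W.~Tuschmann, \emph{Nilpotency, almost nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann. of Math. 171 (2010).
\bibitem[KS90]{KS} S.~Kwasik and R.~Schultz, \emph{Positive scalar curvature and periodic fundamental groups}, Comment. Math. Helv. 65 (1990).
\bibitem[Mil66]{Milnor} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966).
\bibitem[Mil68]{Milnor2} J.~Milnor, \emph{Infinite cyclic coverings}, in: Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.
\bibitem[MTW76]{MTW} I.~Madsen, C.~B.~Thomas and C.~T.~C.~Wall, \emph{The topological spherical space form problem II}, Topology 15 (1976).
\bibitem[MY19]{MY} A.~Mitsuishi and T.~Yamaguchi, \emph{Good coverings of Alexandrov spaces}, Trans. Amer. Math. Soc. 372 (2019).
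\bibitem[Per94]{Per} G.~Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, St. Petersburg Math. J. 5 (1994).
\bibitem[Pet71]{Petrie} T.~Petrie, \emph{Free metacyclic group actions on homotopy spheres}, Ann. of Math. 94 (1971).
\bibitem[Rig78]{Rigas} A.~Rigas, \emph{Geodesic spheres as generators of the homotopy groups of O, BO}, J. Differential Geom. 13 (1978).
\bibitem[Swa60]{Swan} R.~G.~Swan, \emph{Periodic resolutions for finite groups}, Ann. of Math. 72 (1960).
\bibitem[Wal99]{Wall} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.
\bibitem[Wol11]{Wolf} J.~A.~Wolf, \emph{Spaces of constant curvature}, 6th ed., AMS Chelsea, 2011.
\bibitem[Yam12]{Yam} T.~Yamaguchi, \emph{Collapsing and essential coverings}, arXiv:1205.0441.
\end{thebibliography}

\end{document}
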